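\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=136mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\wot}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
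\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Tensor products of nest algebras, Carleson embeddings, and distance estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arveson's formula recovers the distance from an operator to a nest algebra from the norms of its lower left corners. We study the corresponding estimate for the tensor product of two nest algebras, allowing a constant and all invariant subspaces. We prove that the best constant is comparable to $\log n$, where $n$ is the cardinality of the smaller nest. The example is the logarithm of a martingale differentiation operator, whose corners are controlled by a vectorial Carleson embedding. There are three corollaries. First, a tensor product of finitely many nest algebras is hyperreflexive only if at most one nest is infinite, and conversely. In particular, hyperreflexivity fails for commutative subspace lattices of width two. Second, small perturbations of such a lattice need not be implemented by operators near the identity. Third, the Nehari--Page theorem fails on the bidisc even if one tests with all submodules spanned by monomials.
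\end{abstract}

\section{Introduction}
All Hilbert spaces below are complex, nonzero, and separable. The algebra of bounded operators on $\HC$ is written $\LC(\HC)$, and $\wot$ stands for the weak$^*$-closed spatial tensor product. Projections are orthogonal, and $P^\perp=I-P$. Given a set $\NC$ of projections, $\Alg\NC$ consists of the operators $A$ such that $P^\perp AP=0$ for all $P\in\NC$. Given an algebra $\AC$, $\Lat\AC$ consists of the projections $P$ such that $P^\perp AP=0$ for all $A\in\AC$.

We begin with the one-parameter theory, where the distance problem has an exact solution.

\subsection{Hankel operators and nest algebras}
Let $P_+$ be the projection of $L^2(\T,\HC)$ onto $H^2(\HC)$, and let $\phi$ be a bounded $\LC(\HC)$-valued function on $\T$. The theorems of Nehari \cite{Nehari} and Page \cite{Page} state that the distance from $\phi$ to the bounded analytic functions is the norm of the Hankel operator $P_+^\perp\phi P_+$.

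A \emph{nest} is a strongly closed, totally ordered set of projections containing $0$ and $I$. Its cardinality is written $|\NC|$, and $\Alg\NC$ is called a nest algebra. The basic example is the algebra $\TC_n$ of upper triangular $n\times n$ matrices. The role of the Hankel operator is now played by the corners $P^\perp TP$:

\begin{proposition}[Arveson \cite{Arveson}]\label{Prop:Arveson}
If $\NC$ is a nest on $\HC$ and $T\in\LC(\HC)$, then
\[
\dist(T,\Alg\NC)=\sup_{P\in\NC}\|P^\perp TP\|.
\]
\end{proposition}
The distance is attained, by weak$^*$-compactness.

\subsection{Distance estimates}
For a weak$^*$-closed subspace $\SC\subseteq\LC(\HC)$, put
\[
\beta(T,\SC)=\sup\left\{|\langle T\xi,\eta\rangle|;\ \|\xi\|\le1,\ \|\eta\|\le 1,\ \eta\perp\SC\xi\right\}.
\]
Clearly $\beta(T,\SC)\le\dist(T,\SC)$. If $\SC$ is a unital algebra, then $\beta(T,\SC)$ is the supremum of $\|P^\perp TP\|$ over $P\in\Lat\SC$, as one sees by projecting onto the closure of $\SC\xi$.

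\begin{definition}
The \emph{distance constant} $\kappa(\SC)$ is the least $\kappa\in[1,\infty]$ such that $\dist(T,\SC)\le\kappa\,\beta(T,\SC)$ for all $T$. If it is finite, then $\SC$ is called \emph{hyperreflexive}.
\end{definition}

Thus nest algebras have distance constant $1$. Abelian von Neumann algebras have constant at most $2$ \cite{Rosenoer}, and the analytic Toeplitz operators are hyperreflexive \cite{Davidson1987}. A recent preprint \cite{OpenAI} gives a universal constant for all von Neumann algebras.

On the other hand, Davidson and Power \cite{Davidson-Power} found a commutative subspace lattice whose algebra is not hyperreflexive. Their method, extended by Larson \cite{Larson}, is to amplify a finite-dimensional example by taking tensor powers. The number of nests needed to generate the resulting lattices tends to infinity. This leaves the lattices of \emph{finite width}, meaning those generated by finitely many commuting nests. The model case is
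\[
\AC(\NC,\MC)=\Alg\left\{N\otimes I,\ I\otimes M;\ N\in\NC,\ M\in\MC\right\},
\]
which equals $\Alg\NC\wot\Alg\MC$ \cite{GHL}. It is related to a nest algebra as $H^\infty(\D^2)$ is to $H^\infty(\D)$.

To our knowledge, it has remained open whether these algebras are hyperreflexive, and more generally whether hyperreflexivity passes to tensor products. See \cite{DavidsonBook} for background, and \cite{Davidson-Levene,ELT} for positive results on tensor products. A related negative result is that a bounded big Hankel operator on the bidisc need not have a bounded symbol \cite{Bakonyi-Timotin,Ferguson-Sadosky}. That result only involves the corner given by a quadrant. The quantity $\beta$ involves every staircase, however irregular, and the difficulty is to control them all at once.

\subsection{Fractional differentiation and Carleson embeddings}
Our approach has a parallel in the work of Rydhe \cite{Rydhe} on vectorial Hankel operators. Let $\Gamma_\phi$ be the Hankel matrix $[\hat\phi(m+n)]$ of an $\LC(\HC)$-valued analytic function, and let $Dz^n=(1+n)z^n$. Rydhe proved that, for $\alpha>0$, the operator $D^\alpha\Gamma_\phi$ is bounded on $H^2(\HC)$ precisely when
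\[
\int_\D\left\|(D^{1+\alpha}\phi)(z)f(\bar z)\right\|^2(1-|z|^2)\,dA(z)\lesssim\|f\|^2_{H^2(\HC)}
\]
for all polynomials $f$. Using examples of Davidson and Paulsen \cite{Davidson-Paulsen}, he deduced that such embedding conditions, which describe the Nehari distance for scalar symbols, no longer do so for operator-valued ones.

In our setting, the corners of a function of $D$ are estimated by a Carleson embedding, and vectorial data are used to separate this estimate from the distance. Our $D$ is a martingale model of differentiation, and the function is $\log D$, the derivative of $D^\alpha$ at $\alpha=0$. We borrow from \cite{Rydhe,Davidson-Paulsen} the device of turning a matrix into a symbol by multiplying it with diagonal matrices of monomials. The theorems of those papers are not needed in the proofs.

\subsection{Main result and corollaries}
\begin{theorem}\label{Thm:Main}
Let $\NC$ and $\MC$ be nests, and let $n=\min\{|\NC|,|\MC|\}\le\infty$. Then
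\[
\kappa\left(\Alg\NC\wot\Alg\MC\right)\approx\log n,
\]
with absolute bounds. In particular, $\kappa(\TC_n\otimes\TC_n)\approx\log n$ for $n\ge2$, and the tensor product of the algebras of two infinite nests is never hyperreflexive.
\end{theorem}

The upper bound is a simple consequence of Proposition \ref{Prop:Arveson}. The content of the theorem is that the full invariant subspace lattice gives no improvement on it. The same arguments handle any number of factors:

\begin{corollary}\label{Cor:Several}
The algebra $\Alg\NC_1\wot\cdots\wot\Alg\NC_d$ is hyperreflexive if and only if at most one of the nests $\NC_1,\ldots,\NC_d$ is infinite.
\end{corollary}

Suppose next that $U$ is unitary, and that $\|UPU^*-P\|\le\varepsilon$ for all $P$ in a nest $\NC$. Proposition \ref{Prop:Arveson} gives $A\in\Alg\NC$ with $\|U^*-A\|\le\varepsilon$. Then $S=UA$ maps the range of each $P$ into that of $UPU^*$, and $\|S-I\|\le\varepsilon$. Imaginary powers of $D$ show that this stability is lost for two nests:

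\begin{corollary}\label{Cor:Perturbation}
Let $\NC$ and $\MC$ be infinite nests, $\AC=\AC(\NC,\MC)$, and $\varepsilon>0$. There is a unitary $U$ such that
\[
\|UPU^*-P\|\le\varepsilon,\quad P\in\Lat\AC,
\]
while $\|S-I\|\ge1-\varepsilon$ for every operator $S$ that maps the range of each $P\in\Lat\AC$ into the range of $UPU^*$.
\end{corollary}

We now return to Hankel operators. Call $\Omega\subseteq\Z^2$ an \emph{upper set} if $\Omega+\N_0^2\subseteq\Omega$. Let $P_\Omega$ be the projection of $L^2(\T^2,\HC)$ onto the functions with spectrum in $\Omega$. The operator $P_\Omega^\perp\phi P_\Omega$ vanishes if $\phi$ is analytic, and for $\Omega=\N_0^2$ it is the big Hankel operator.

\begin{corollary}\label{Cor:Hankel}
For each $r\in\N$ there is a trigonometric polynomial $\phi$ on $\T^2$, with values in the $4^r\times4^r$ matrices, such that $\|P_\Omega^\perp\phi P_\Omega\|\le173$ for every upper set $\Omega$, while
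\[
\|\phi-\psi\|_{L^\infty(\T^2)}\ge\frac{r-1}{2}
\]
for every bounded analytic matrix function $\psi$ on $\D^2$.
\end{corollary}

Finally, one may ask about the tensor product problem when one factor is all of $\LC(\HC)$. This is the question of whether hyperreflexivity implies \emph{complete} hyperreflexivity, see \cite{Davidson-Levene}. We record an elementary counterexample, which is independent of Theorem \ref{Thm:Main} and which we have not seen elsewhere.

\begin{proposition}\label{Prop:Complete}
There is a hyperreflexive unital algebra $\BC$ such that $\BC\wot\LC(\ell^2)$ is not hyperreflexive.
\end{proposition}

Section \ref{Sec:Prelim} introduces the ordered set and the martingale on which the example is built. Theorem \ref{Thm:Main} is proved in Section \ref{Sec:Proof}, and its corollaries in Section \ref{Sec:Corollaries}. Section \ref{Sec:Complete} contains the proof of Proposition \ref{Prop:Complete}.

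\section{Preliminaries and further notation}\label{Sec:Prelim}
We write $\N=\{1,2,\ldots\}$ and $\N_0=\N\cup\{0\}$. The relation $X\lesssim Y$ means that $X\le CY$ for some constant $C$, and $X\approx Y$ means that $X\lesssim Y\lesssim X$. Standard basis vectors are denoted by $e_a$, and $e_{ba}$ is the matrix unit that takes $e_a$ to $e_b$. The trace norm is $\|\cdot\|_1$.

Let $Q=\{1,2,3,4\}$, partially ordered by the two relations $1\prec2$ and $3\prec4$. An antichain in $Q$ is a set with at most one element from each of the pairs $\{1,2\}$ and $\{3,4\}$. The order on $Q$ is the intersection of the linear orders
\begin{equation}\label{Eq:TwoOrders}
1<2<3<4\quad\textnormal{and}\quad 3<4<1<2.
\end{equation}

Fix $r\in\N$. The elements of $Q^k$, $0\le k\le r$, are called words of length $k$. We write $|v|$ for the length of $v$, and $vw$ for concatenation. For distinct $a,b\in Q^r$, we declare that $b\prec a$ if $b_j\prec a_j$ at the first index $j$ where the words differ. As usual, $b\preceq a$ also allows equality.

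Each order in \eqref{Eq:TwoOrders} induces a lexicographic linear order on $Q^r$. Let $p_1(a),p_2(a)\in\{1,\ldots,4^r\}$ be the positions of $a$ in these two orders. By construction,
\begin{equation}\label{Eq:Dimension}
b\preceq a\iff p_1(b)\le p_1(a)\ \textnormal{ and }\ p_2(b)\le p_2(a),
\end{equation}
and both inequalities are strict if $b\prec a$. We set
\[
\HC_r=\ell^2(Q^r)=(\C^4)^{\otimes r},\qquad \AC_r=\operatorname{span}\{e_{ba};\ b\preceq a\}.
\]

Consider the operator on $\C^4=\ell^2(Q)$ given by
\[
\Pi=\frac12\begin{pmatrix}I&H\\H&I\end{pmatrix},\qquad H=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
Since $H=H^*$ and $H^2=I$, this is a projection of rank two. It is the familiar example of a positive matrix, with the pattern of a four-cycle, that is not a sum of positive rank one matrices with that pattern, cf. \cite{AHMR}. We need two of its properties. The first is that
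\begin{equation}\label{Eq:Zeros}
\Pi_{ii}=\tfrac12\ \textnormal{ for all }i,\qquad \Pi_{ij}=\Pi_{ji}=0\ \textnormal{ if }i\prec j.
\end{equation}
The second is that, with $\mathbf 1_S$ denoting the coordinate projection onto $S\subseteq Q$,
\begin{equation}\label{Eq:Angle}
\|\mathbf 1_S\Pi\|\le\theta:=\cos\frac\pi8<1\quad\textnormal{for every antichain }S.
\end{equation}
Indeed, we may assume that $S$ has two elements. Then $\mathbf 1_S\Pi\mathbf 1_S$ is a $2\times2$ matrix with diagonal entries $1/2$ and off-diagonal entries $\pm2^{-3/2}$, so its norm is $1/2+2^{-3/2}=\theta^2$. We put
\[
C_0=(1-\theta)^{-2}<173.
\]

For $f\in\HC_r$ and $|v|=k$, define $f_v\in\HC_{r-k}$ by $f_v(w)=f(vw)$. Here $\HC_0=\C$. The operators
\[
E_k=I^{\otimes k}\otimes\Pi^{\otimes(r-k)},\quad 0\le k\le r,
\]
form an increasing sequence of projections with $E_r=I$, and $(E_kf)_v=\Pi^{\otimes(r-k)}f_v$. If $\Pi$ were the projection onto the constants, these would be the usual conditional expectations. In our case, the ``average'' $\Pi^{\otimes(r-k)}f_v$ is a vector in a space of dimension $2^{r-k}$.

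Let $\Delta_0=E_0$ and $\Delta_k=E_k-E_{k-1}$ for $k\ge1$. Our normalized differentiation operator is
\[
D=\sum_{k=0}^r2^{k-r}\Delta_k.
\]
For $c=(c_0,\ldots,c_{r-1})\in\C^r$ we write
\[
T_c=\sum_{k=0}^{r-1}c_kE_k,\qquad \|c\|_\infty=\max_k|c_k|.
\]
Summation by parts shows that, for any function $m$ with $m(1)=0$,
\begin{equation}\label{Eq:Abel}
m(D)=T_c,\quad\textnormal{where }c_k=m(2^{k-r})-m(2^{k+1-r}).
\end{equation}
In particular, $-\log_2D=T_{(1,\ldots,1)}$.

\section{Proof of Theorem \ref{Thm:Main}}\label{Sec:Proof}
The lower bound has three steps. We show that the corners of $T_c$ are controlled by $\max|c_k|$, that the distance from $T_c$ to $\AC_r$ is essentially at least $\frac12|\sum c_k|$, and that both statements carry over to $\AC(\NC,\MC)$. The upper bound is proved last.

\begin{definition}
A set $\WC$ of words of length at most $r$ is \emph{thin} if it contains all initial segments of its members, and if $\{i\in Q;\ vi\in\WC\}$ is an antichain for every word $v$.
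\end{definition}

The following vectorial Carleson embedding is the main estimate. It is proved in Subsection \ref{Subsec:Carleson}.

\begin{lemma}\label{Lemma:Carleson}
If $\WC$ is thin, then
\[
\sum_{v\in\WC}\left\|\Pi^{\otimes(r-|v|)}f_v\right\|^2\le C_0\|f\|^2,\quad f\in\HC_r.
\]
\end{lemma}

We say that a pair $(\xi,\eta)$ of vectors in $\HC_r$ is \emph{separated} if $\xi(a)\eta(b)=0$ whenever $b\prec a$. No condition is imposed for $b=a$. This will be useful for nests without atoms.

\begin{lemma}\label{Lemma:Corners}
If $(\xi,\eta)$ is separated, then $|\langle T_c\xi,\eta\rangle|\le C_0\|c\|_\infty\|\xi\|\|\eta\|$.
\end{lemma}
\begin{proof}
Let $\WC$ be the set of words $v$ for which both $\xi_v\ne0$ and $\eta_v\ne0$. It contains all initial segments of its members. Suppose that $vi,vj\in\WC$ with $i\prec j$. Then $\eta(b)\ne0$ for some $b$ beginning with $vi$, and $\xi(a)\ne0$ for some $a$ beginning with $vj$. Since $b\prec a$, this is impossible. Hence $\WC$ is thin.

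Words outside $\WC$ do not contribute to $\langle E_k\xi,\eta\rangle$, and so
\[
\langle T_c\xi,\eta\rangle=\sum_{v\in\WC,\ |v|<r}c_{|v|}\left\langle\Pi^{\otimes(r-|v|)}\xi_v,\Pi^{\otimes(r-|v|)}\eta_v\right\rangle.
\]
Apply the Cauchy--Schwarz inequality, and then Lemma \ref{Lemma:Carleson} to both $\xi$ and $\eta$.
\end{proof}

\begin{lemma}\label{Lemma:Distance}
For every $c\in\C^r$,
\[
\dist(T_c,\AC_r)\ge\frac12\left(\left|\sum_{k=0}^{r-1}c_k\right|-\|c\|_\infty\right).
\]
\end{lemma}
\begin{proof}
Put $W=2^{-r}E_0-4^{-r}I$. Both terms are positive operators of trace one, so $\|W\|_1\le2$. The $(a,b)$ entry of $E_0$ is $\prod_j\Pi_{a_jb_j}$. By \eqref{Eq:Zeros}, this equals $2^{-r}$ if $b=a$, and it vanishes if $b\prec a$. Hence $\tr(We_{ba})=0$ whenever $b\preceq a$, that is, $W$ annihilates $\AC_r$.

Since $E_0E_k=E_0$ and $\tr E_k=4^k2^{r-k}$, we have $\tr(WE_k)=1-2^{k-r}$. For $A\in\AC_r$ it follows that
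\[
2\|T_c-A\|\ge|\tr(WT_c)|=\left|\sum_{k=0}^{r-1}c_k\left(1-2^{k-r}\right)\right|.
\]
It remains to note that $\sum_{k<r}2^{k-r}<1$.
\end{proof}

\begin{lemma}\label{Lemma:Transfer}
Let $\NC$ and $\MC$ each have more than $4^r$ elements, and put $\AC=\AC(\NC,\MC)$. There is an isometry $J$, from $\HC_r$ into the space on which $\AC$ acts, such that for all $c\in\C^r$
\[
\beta(JT_cJ^*,\AC)\le C_0\|c\|_\infty\quad\textnormal{and}\quad\dist(JT_cJ^*,\AC)\ge\dist(T_c,\AC_r).
\]
\end{lemma}
\begin{proof}
Choose $N_0<N_1<\cdots<N_{4^r}$ in $\NC$, and unit vectors $x_i$ in the range of $N_i-N_{i-1}$. Choose unit vectors $y_i$ in the same way from $\MC$. Define
\[
Je_a=x_{p_1(a)}\otimes y_{p_2(a)},\quad a\in Q^r.
\]
These vectors are orthonormal, so $J$ is an isometry.

Let $A\in\AC$. The range of $N_{p_1(a)}\otimes I$ is invariant for $A$ and contains $Je_a$. Therefore $\langle AJe_a,Je_b\rangle=0$ if $p_1(b)>p_1(a)$. The same holds for $p_2$. By \eqref{Eq:Dimension}, $J^*AJ\in\AC_r$, and thus
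\[
\|JT_cJ^*-A\|\ge\|T_c-J^*AJ\|\ge\dist(T_c,\AC_r).
\]

If $i<j$, then the rank one operator $\langle\,\cdot\,,x_j\rangle x_i$ belongs to $\Alg\NC$. Indeed, it annihilates the range of every $N\le N_{j-1}$, and its range is contained in that of every $N\ge N_{j-1}$. The same holds for the $y_i$. Consequently $Je_{ba}J^*\in\AC$ whenever $b\prec a$. If now $\eta\perp\AC\xi$, then
\[
(J^*\xi)(a)\,\overline{(J^*\eta)(b)}=\langle Je_{ba}J^*\xi,\eta\rangle=0,\quad b\prec a.
\]
Hence $(J^*\xi,J^*\eta)$ is separated, and the bound for $\beta$ follows from Lemma \ref{Lemma:Corners}.
\end{proof}

We apply this to $T=-J(\log_2D)J^*$, for which $c=(1,\ldots,1)$. Lemmas \ref{Lemma:Distance} and \ref{Lemma:Transfer} give $\beta(T,\AC)\le C_0$ and $\dist(T,\AC)\ge(r-1)/2$. Therefore
\[
\kappa\left(\AC(\NC,\MC)\right)\ge\frac{r-1}{2C_0}\quad\textnormal{whenever }4^r<n.
\]
Since also $\kappa\ge1$, this proves the lower bound in Theorem \ref{Thm:Main}, including the case $n=\infty$.

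The upper bound is the case $d=2$ of the next lemma, applied to the nests $\NC\otimes I$ and $I\otimes\MC$, with the smaller one listed first.

\begin{lemma}\label{Lemma:Upper}
Let $\NC_1,\ldots,\NC_d$ be mutually commuting nests on one Hilbert space, with $|\NC_j|\le n<\infty$ for $j<d$. Then $\AC=\bigcap_j\Alg\NC_j$ satisfies
\[
\kappa(\AC)\le d\left(2+\lceil\log_2n\rceil\right)^{d-1}.
\]
\end{lemma}
\begin{proof}
For $j<d$, let $F_1,F_2,\ldots$ be the differences of consecutive elements of $\NC_j$, in increasing order. The triangular truncation $\PC_jX=\sum_{i\le l}F_iXF_l$ is an idempotent with range $\Alg\NC_j$. It preserves each of the other nest algebras, since these contain the $F_i$.

Repeated bisection of the index set writes $\PC_jX$ as a sum of at most $L=1+\lceil\log_2n\rceil$ operators of the form $\sum_\nu G_\nu XG'_\nu$. Here the projections $G_\nu$ are mutually orthogonal, and so are the $G'_\nu$. Hence $\|\PC_j\|\le L$.

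Suppose that $\beta(T,\AC)\le1$. Since $\NC_j\subseteq\Lat\AC$, Proposition \ref{Prop:Arveson} gives $T=A_j+B_j$ with $A_j\in\Alg\NC_j$ and $\|B_j\|\le1$, for each $j\le d$. The operator $A=\PC_1\cdots\PC_{d-1}A_d$ belongs to $\AC$. As $T-\PC_jT=B_j-\PC_jB_j$ for $j<d$, we have
\[
T-A=\sum_{j<d}\PC_1\cdots\PC_{j-1}(B_j-\PC_jB_j)+\PC_1\cdots\PC_{d-1}B_d.
\]
Each of the $d$ terms has norm at most $(1+L)^{d-1}$.
\end{proof}

Only the Carleson embedding now remains to be proved.

\subsection{Proof of Lemma \ref{Lemma:Carleson}}\label{Subsec:Carleson}
Let $B_k$ be the coordinate projection onto those $a\in Q^r$ whose initial segment of length $k$ belongs to $\WC$. The sum to be estimated is $\sum_{k=0}^r\|B_kE_kf\|^2$. We claim that
\begin{equation}\label{Eq:Decay}
\|B_kE_s\|\le\theta^{k-s},\quad0\le s\le k\le r.
\end{equation}

Let $g=E_sg$ and $s<k$. Take $v\in\WC$ with $|v|=k-1$, and let $S_v$ be the antichain $\{i;\ vi\in\WC\}$. Since $E_{k-1}g=g$, the vector $g_v\in\C^4\otimes\HC_{r-k}$ is fixed by $\Pi\otimes I$. By \eqref{Eq:Angle},
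\[
\sum_{i\in S_v}\|g_{vi}\|^2=\left\|(\mathbf 1_{S_v}\Pi\otimes I)g_v\right\|^2\le\theta^2\|g_v\|^2.
\]
Every word of length $k$ in $\WC$ extends a word of length $k-1$ in $\WC$. Summing over $v$ therefore gives $\|B_kg\|\le\theta\|B_{k-1}g\|$, and \eqref{Eq:Decay} follows by iteration.

Now $E_kf=\sum_{s\le k}\Delta_sf$, and $\Delta_sf$ lies in the range of $E_s$. Thus
\[
\|B_kE_kf\|\le\sum_{s=0}^k\theta^{k-s}\|\Delta_sf\|.
\]
By Young's convolution inequality and the orthogonality of the $\Delta_s$,
\[
\sum_{k=0}^r\|B_kE_kf\|^2\le\frac1{(1-\theta)^2}\sum_{s=0}^r\|\Delta_sf\|^2=C_0\|f\|^2.
\]
This proves Lemma \ref{Lemma:Carleson}, and with it Theorem \ref{Thm:Main}.\qed

\begin{remark}
The argument needs vectorial averages. The embedding rests on \eqref{Eq:Angle}, while the distance estimate rests on the zeros in \eqref{Eq:Zeros}. If a rank one projection has these zeros, then its range is supported on an antichain, so \eqref{Eq:Angle} fails for every $\theta<1$.
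\end{remark}

\section{Proofs of the corollaries}\label{Sec:Corollaries}

\subsection{Proof of Corollary \ref{Cor:Several}}
By \cite{GHL}, the algebra in question is the intersection of the algebras of the $d$ commuting nests $I\otimes\cdots\otimes\NC_j\otimes\cdots\otimes I$. If at most one nest is infinite, then Lemma \ref{Lemma:Upper} applies.

Suppose that $\NC_1$ and $\NC_2$ are infinite. We extend the isometry of Lemma \ref{Lemma:Transfer} by adding one tensor factor to $Je_a$ for each further nest. For an infinite nest, we choose vectors $x_i$ as before and use $x_{p_1(a)}$. For a finite nest, we use a fixed unit vector $w$ in the range of its smallest nonzero element, and note that $\langle\,\cdot\,,w\rangle w$ belongs to its algebra.

The first two factors still ensure that $J^*AJ\in\AC_r$ for every $A$ in the tensor product. Moreover, $Je_{ba}J^*$ still belongs to the tensor product when $b\prec a$. These are the only facts used in Lemma \ref{Lemma:Transfer}. Hence the distance constant is at least $(r-1)/(2C_0)$ for every $r$.\qed

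\begin{remark}
For fixed $d\ge2$, the same proof shows that
\[
\log n\lesssim\kappa(\TC_n^{\otimes d})\lesssim(\log n)^{d-1}.
\]
We do not know the exact order of growth when $d\ge3$.
\end{remark}

\subsection{Proof of Corollary \ref{Cor:Perturbation}}
Let $J$ be as in Lemma \ref{Lemma:Transfer}, put $t=\pi/(r\log2)$, and define the unitary operator
\[
U=I+J(D^{it}-I)J^*.
\]
By \eqref{Eq:Abel}, $U-I=JT_cJ^*$ and $U^*-I=JT_{\bar c}J^*$, where
\[
c_k=e^{i\pi(k-r)/r}-e^{i\pi(k+1-r)/r}.
\]
Thus $\|c\|_\infty\le\pi/r$ and $\sum_kc_k=-2$. For $P\in\Lat\AC$, Lemma \ref{Lemma:Transfer} gives
\[
\|UPU^*-P\|=\|UP-PU\|=\max\left\{\|P^\perp UP\|,\|P^\perp U^*P\|\right\}\le\frac{\pi C_0}{r}.
\]
If $S$ is as in the statement, then $U^*S$ leaves the range of every $P\in\Lat\AC$ invariant, so $U^*S\in\AC$. By Lemmas \ref{Lemma:Distance} and \ref{Lemma:Transfer},
\[
\|S-I\|=\|U^*S-U^*\|\ge\dist(U^*-I,\AC)\ge1-\frac{\pi}{2r}.
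\]
It suffices to take $r\ge\pi C_0/\varepsilon$.\qed

\subsection{Proof of Corollary \ref{Cor:Hankel}}
Write $p(a)=(p_1(a),p_2(a))\in\Z^2$, and use multi-index notation on $\T^2$. Let $T=-\log_2D$, and define
\[
V(z)=\diag\left(z^{p(a)}\right)_{a\in Q^r},\qquad\phi(z)=V(z)^*\,T\,V(z).
\]
Let $\Omega$ be an upper set, and let $f=P_\Omega f$ and $g=P_\Omega^\perp g$ belong to $L^2(\T^2,\HC_r)$. Denote the Fourier coefficients of $Vf$ and $Vg$ by $\xi^{(\nu)}$ and $\eta^{(\nu)}$, $\nu\in\Z^2$.

If $\xi^{(\nu)}(a)\ne0$, then $\nu-p(a)\in\Omega$. If in addition $b\prec a$, then \eqref{Eq:Dimension} shows that $\nu-p(b)\in\Omega$, and hence $\eta^{(\nu)}(b)=0$. So each pair $(\xi^{(\nu)},\eta^{(\nu)})$ is separated. Parseval's identity and Lemma \ref{Lemma:Corners} yield
\[
|\langle\phi f,g\rangle|=\Big|\sum_\nu\langle T\xi^{(\nu)},\eta^{(\nu)}\rangle\Big|\le C_0\sum_\nu\|\xi^{(\nu)}\|\|\eta^{(\nu)}\|\le C_0\|f\|\|g\|.
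\]

Now let $\psi$ be bounded and analytic, and let $A$ be the mean of $V\psi V^*$ over $\T^2$. The $(b,a)$ entry of $A$ is the Fourier coefficient of $\psi_{ba}$ at $p(a)-p(b)$. By \eqref{Eq:Dimension}, it vanishes unless $b\preceq a$, so $A\in\AC_r$. Since $T-A$ is the mean of $V(\phi-\psi)V^*$, Lemma \ref{Lemma:Distance} gives
\[
\|\phi-\psi\|_{L^\infty(\T^2)}\ge\|T-A\|\ge\frac{r-1}{2}.
\]
This completes the proof.\qed

\section{Operator coefficients}\label{Sec:Complete}
Here we prove Proposition \ref{Prop:Complete}. Let $\ell^2=\ell^2(\N_0)$, let $X^t$ denote the transpose of $X$, and put
\[
\SC=\{X\in\LC(\ell^2);\ X^t=-X\}.
\]
Hyperreflexivity of this space is known \cite{BKP}, but the proof is short. Given $T$, let $R=(T+T^t)/2$, so that $T-R\in\SC$. For a unit vector $u$ we have $\bar u\perp\SC u$, and therefore $|u^tRu|=|u^tTu|\le\beta(T,\SC)$. Polarization and the parallelogram law give $\|R\|\le\beta(T,\SC)$. Hence $\kappa(\SC)=1$.

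Next let $\widetilde\SC=\SC\wot\LC(\ell^2)$. Fix $n$, let $C_1,\ldots,C_{n^2}$ be the matrix units $e_{ij}$ with $1\le i,j\le n$, and put
\[
T=\sum_{k=1}^{n^2}e_{k0}\otimes C_k.
\]
Suppose that $\xi=\sum_i\xi_i\otimes e_i$ and $\eta=\sum_j\overline{\eta_j}\otimes e_j$ are unit vectors with $\eta\perp\widetilde\SC\xi$. Then $\eta_j^tX\xi_i=0$ for all $i,j$ and all $X\in\SC$. This forces each $\xi_i$ to be linearly dependent with each $\eta_j$. Thus $\xi=u\otimes x$ and $\eta=\bar u\otimes y$ for some unit vectors $u,x,y$, and
\[
|\langle T\xi,\eta\rangle|=\Big|u_0\sum_{k=1}^{n^2}u_k\langle C_kx,y\rangle\Big|\le|u_0|\left(1-|u_0|^2\right)^{1/2}\le\frac12.
\]
So $\beta(T,\widetilde\SC)\le1/2$.

On the other hand, let $R=T-X$ with $X\in\widetilde\SC$. The operator entries of $R$ satisfy $R_{k0}+R_{0k}=C_k$ for $1\le k\le n^2$. Let $F$ be the projection onto the span of $e_1,\ldots,e_n$. In the Hilbert--Schmidt norm, both $\sum_k\|FR_{k0}F\|_2^2$ and $\sum_k\|FR_{0k}F\|_2^2$ are at most $n\|R\|^2$, while $\sum_k\|C_k\|_2^2=n^2$. Hence $n\le2\sqrt n\,\|R\|$. It follows that $\kappa(\widetilde\SC)\ge\sqrt n$ for every $n$.

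To obtain an algebra, put
\[
\BC=\left\{\begin{pmatrix}\lambda I&X\\0&\mu I\end{pmatrix};\ \lambda,\mu\in\C,\ X\in\SC\right\}.
\]
Its four entries range independently over the spaces $\BC_{11}=\BC_{22}=\C I$, $\BC_{12}=\SC$, and $\BC_{21}=\{0\}$. Each of these has distance constant at most $2$ (for $\C I$, see \cite{Rosenoer}). Testing on vectors with one nonzero component shows that $\beta(Y_{ij},\BC_{ij})\le\beta(Y,\BC)$ for every block matrix $Y$. Thus $\kappa(\BC)\le8$.

Finally, let $Y$ have the above operator $T$ as its $(1,2)$ entry, and zeros elsewhere. Then
\[
\beta\left(Y,\BC\wot\LC(\ell^2)\right)\le\beta(T,\widetilde\SC),\qquad\dist\left(Y,\BC\wot\LC(\ell^2)\right)\ge\dist(T,\widetilde\SC).
\]
Therefore $\BC\wot\LC(\ell^2)$ is not hyperreflexive.\qed

\end{document}
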